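\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\real}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SH}{\mathcal{H}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SP}{\mathcal{P}}

\begin{document}

\title{Fast decay of correlations of expanding equilibrium states
of maps with arbitrary critical sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider H\"older potentials for $C^1$ local diffeomorphisms and for
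$C^\infty$ maps with arbitrary critical sets, in any dimension. If the map is
topologically exact and the equilibrium states have only positive Lyapunov
exponents, we prove that there is a single equilibrium state and that it has
exponential decay of correlations. Neither a bound on the oscillation of the
potential nor an entropy gap is assumed. Without transitivity we obtain
finitely many ergodic equilibrium states, exponentially mixing up to a period,
provided that their supports are nowhere contained in hypersurfaces. Examples
show that this proviso cannot be removed.
\end{abstract}

\section{Introduction}

For a uniformly expanding map, a H\"older potential has one equilibrium state,
and its correlations decay exponentially. Both properties can fail when the
expansion holds only on average, as intermittent maps show~\cite{S3}. In those
examples some equilibrium state has a zero Lyapunov exponent. We ask whether a
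non-positive exponent is the only obstruction.

Arbieto and Matheus~\cite{AM} proved uniqueness, exponential decay and the
central limit theorem for a class of local diffeomorphisms with a Markov
partition and very weak contraction, and for potentials of small oscillation.
The Markov partition was removed by Varandas and Viana~\cite{VV} for
uniqueness, and by Castro and Varandas~\cite{CV} for the decay. Afonso, Ramos
and Siqueira~\cite{ARS} obtained a spectral gap for hyperbolic potentials, still
under quantitative restrictions on the map and on the potential.

For maps with critical points in higher dimension, see~\cite{AOS,Li,PV} for
finiteness and uniqueness. In particular, Pinheiro and Varandas~\cite{PV} proved
uniqueness for strongly transitive maps with non-degenerate critical set
whenever all equilibrium states are expanding. Their theorem gives no rate of
mixing. The closest result on rates is due to Delplanque and Li~\cite{DL}. They
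prove exponential mixing for $C^\infty$ maps in dimension $d$ with the entropy
gap
\begin{equation}\label{e.SEE}
h_{top}(f)>(d-1)\lim_{n\to\infty}\frac1n\log^+\sup\|Df^n\|,
\end{equation}
for measures of maximal entropy and for potentials sufficiently close to zero.
For arbitrary H\"older potentials of one-dimensional maps, see~\cite{IR,LR}.

Our main result needs none of these quantitative assumptions:

\begin{quote}
\emph{Let $f$ be a topologically exact $C^\infty$ map and $\phi$ a H\"older
potential whose equilibrium states have only positive Lyapunov exponents. Then
the equilibrium state is unique, has exponential decay of correlations and
satisfies the central limit theorem.}
\end{quote}

The general plan comes from Buzzi, Crovisier and Sarig~\cite{BCS}: exponential
tails follow from the continuity of Lyapunov exponents along measures of almost
maximal free energy. As in~\cite{DL}, this continuity amounts to the uniform
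integrability of $\log|\det Df|$, which we study with Yomdin theory. After a
close passage by the critical set, an orbit follows the critical values for a
long time. In~\cite{DL}, in the spirit of Buzzi's entropy-expanding
maps~\cite{Bu}, the entropy produced during that time is bounded by the growth
of $d-1$ directions, and this is the source of~(\ref{e.SEE}). The new point
here is that such orbits lose a definite amount of \emph{pressure}, however
small the entropy or the dimension of the equilibrium state may be. This rests
on a non-concentration estimate near hypersurfaces for non-conformal Gibbs
measures. Estimates of that type are known for conformal systems,
see~\cite{DFSU} and its references.

The paper is organized as follows. Section 2 contains the hypotheses and the
statements. In section 3 we lift the equilibrium states to inducing schemes. In
section 4 we show that they do not concentrate near critical values, and in
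section 5 we deduce the uniform integrability of the Jacobian. The main theorems
are proved in section 6. Section 7 contains a spectral gap for local
diffeomorphisms and the counterexamples. Three auxiliary facts are proved in the
appendices.

Two questions are left open by our method:
\begin{itemize}
\item What remains true for maps of finite smoothness with critical points?
\item Is there an analogue for equilibrium states of saddle type, with no
entropy gap?
\end{itemize}

\section{Preliminaries}

Let $M$ be a compact connected Riemannian manifold of dimension $d$, without
boundary. Given $f:M\to M$ and $\phi:M\to\real$, write
$F(\eta)=h_\eta(f)+\int\phi\,d\eta$ for an invariant probability $\eta$. The
pressure is $P=\sup F$, and $\eta$ is an \emph{equilibrium state} if
$F(\eta)=P$. For an iterate $f^N$ we always use the Birkhoff sum $S_N\phi$ as
potential. We write $d_n$ for the Bowen metric, $\SN_\ep(Z)$ for the
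$\ep$-neighborhood of a set $Z$, and $L=\log^+\sup\|Df\|$. The constants
$C,c>0$ may change from line to line.

\subsection{The class of transformations and potentials}

Throughout, $\phi$ is H\"older continuous, and $f$ is \emph{either a $C^1$
local diffeomorphism or an arbitrary $C^\infty$ map}. An ergodic measure is
\emph{expanding} if all its Lyapunov exponents are positive. In that case
$\log|\det Df|$ and $\log\|Df^{-1}\|$ are integrable. Our basic hypothesis is

\medskip
(H1) There is an equilibrium state, and every ergodic equilibrium state is
expanding.
\medskip

Existence is automatic for $C^\infty$ maps~\cite{N}. Put
$X=\bigcap_n f^n(M)$. We call $f$ \emph{topologically exact} if every non-empty
relatively open subset of $X$ is mapped onto $X$ by some iterate. In the absence
of transitivity we use

\medskip
(H2) No non-empty relatively open subset of the support of an ergodic
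equilibrium state is contained in an embedded $C^1$ hypersurface (a point, if
$d=1$).

\subsection{Statement of the main theorems}

We say that $(f,\mu)$ has \emph{exponential decay of correlations} if for each
$0<\alpha\le1$ there are $C,c>0$ such that, for all $u\in L^\infty(\mu)$,
$v\in C^\alpha(M)$ and $n\ge0$,
$$\Big|\int(u\circ f^n)v\,d\mu-\int u\,d\mu\int v\,d\mu\Big|
\le C\|u\|_\infty\|v\|_{C^\alpha}e^{-cn}.$$
It satisfies the \emph{central limit theorem} if, for H\"older $v$ of mean zero,
$S_nv/\sqrt n$ converges in law to the centered Gaussian of variance
$\int v^2d\mu+2\sum_{n\ge1}\int v\,(v\circ f^n)\,d\mu$.

\begin{maintheorem}\label{t.A}
Suppose that $f$ is topologically exact and that (H1) holds. Then there is a
unique equilibrium state. Its support is $X$, it has exponential decay of
correlations, and it satisfies the central limit theorem.
\end{maintheorem}

\begin{maintheorem}\label{t.B}
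Assume (H1) and, if $f$ has critical points, (H2). Then there are finitely many
ergodic equilibrium states. Each has the form $\frac1p\sum_{j<p}f^j_*\mu'$,
where $(f^p,\mu')$ has exponential decay of correlations and satisfies the
central limit theorem.

Suppose moreover that $f$ is a local diffeomorphism and that every open set
meeting the support of an equilibrium state is mapped onto $M$ by some iterate.
Then the equilibrium state is unique and one can take $p=1$.
\end{maintheorem}

There is a simple sufficient condition for (H1) and (H2). Let
$$\Gamma=\max_{0\le k<d}\ \lim_{n\to\infty}\frac1n\log\sup\|\Lambda^kDf^n\|.$$

\begin{maincorollary}\label{c.C}
If $P>\sup\phi+\Gamma$, and in particular if
$\sup\phi-\inf\phi<h_{top}(f)-\Gamma$, then the first part of
theorem~\ref{t.B} applies.
\end{maincorollary}

Some comments are in order.
\begin{itemize}
\item In the setting of~\cite{AM}, the equilibrium states are expanding and the
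Markov cylinders around their typical points shrink. So the second part of
theorem~\ref{t.B} applies there. The decay in~\cite{AM} is stated for integrable
$u$; we recover this for exact local diffeomorphisms in section~\ref{s.gap}.
\item Condition~(\ref{e.SEE}) implies $h_{top}(f)>\Gamma$. Thus
corollary~\ref{c.C} already enlarges the classes of maps and potentials for
which~\cite{DL} obtains exponential mixing.
\item A $C^\infty$ Viana map of $S^1\times I$ gives a map of the torus after
precomposition with a smooth map $\mathbb T^2\to S^1\times I$ that is the
identity near its image. This map is topologically exact~\cite[Theorem C]{AV}.
So theorem~\ref{t.A} applies to all its H\"older potentials satisfying (H1).
\item Intermittent circle maps show that (H1) is needed in theorem~\ref{t.A}.
We prove in section~\ref{s.example} that (H2) is needed in theorem~\ref{t.B}.
\end{itemize}

\section{Non-uniform expansion and inducing schemes}

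\textbf{Standing hypothesis of this section.} Only (H1) is assumed.

\medskip
We use a variant of the hyperbolic times of~\cite{ABV}, and of the nice sets
of Rivera-Letelier~\cite{R} and the nested sets of Pinheiro~\cite{Pi}.

\subsection{Hyperbolic pasts and admissible branches}

Given integers $N,T\ge1$, put
$$g=f^N,\qquad a=\log\|Dg^{-1}\|,\qquad\theta=a+(a-T)^++6.$$
The functions $a$ and $\theta$ are continuous with values in
$(-\infty,+\infty]$. Let $\eta$ be an equilibrium state of $f^p$. As
$N\to\infty$ along multiples of $p$, $\frac1N\int a\,d\eta$ tends to minus the
integral of the smallest exponent. Hence
\begin{equation}\label{e.NT}
\int\theta\,d\eta<0\quad\text{if $N$, and then $T$, are large enough.}
\end{equation}
Let $\hat g$ be the natural extension, with points
$\hat x=(x_j)_{j\in\mathbb Z}$, and let $\hat\eta$ be the lift of $\eta$. Define
$$I(\hat x)=\max\Big\{0,-\sup_{k\ge1}\sum_{j=1}^k\theta(x_{-j})\Big\},
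\qquad\SH=\{I>0\}.$$
The function $I$ is bounded and upper semicontinuous.

\begin{lemma}\label{l.pliss}
If $\eta$ is $g$-invariant and $\theta\in L^1(\eta)$, then
$\int I\,d\hat\eta\ge-\int\theta\,d\eta$. Equality holds if $\theta$ has
negative integral for almost every ergodic component.
\end{lemma}

\begin{proof}
We may suppose that $\eta$ is ergodic and $\int\theta\,d\eta<0$. Then
$V=\sup_{k\ge0}\sum_{j=1}^k\theta(x_{-j})$ is finite almost everywhere, and
$V-V\circ\hat g^{-1}=\theta(x_{-1})+I$. An integrable coboundary of a finite
measurable function has integral zero.
\end{proof}

Let $\rho>0$ be small, depending on $N$ and $T$. For $z\in M$ put
$D_i=B(z,i\rho)$, $i=1,2,3$. An inverse branch $\psi:D_3\to M$ of $g^n$ is
\emph{admissible of order $n$} if
$$\sum_{j=1}^k\theta(g^{n-j}\psi(y))<k\quad\text{for all $y\in D_3$ and
$1\le k\le n$}.$$
We then write $R(\psi)=Nn$. With $a_j=a(g^{n-j}\psi(y))$ and
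$T'=\max\{T,\sup(-a)\}$, admissibility gives
\begin{equation}\label{e.key}
a_1+\dots+a_k\le-5k,\qquad a_1+\dots+a_{k-1}+2a_k^+\le T'-5k.
\end{equation}
In particular, with $\chi=1/N$,
\begin{equation}\label{e.contr}
\|D\psi\|\le e^{-5n},\qquad\|D(f^j\psi)\|\le Ce^{-\chi(R(\psi)-j)}
\quad(0\le j\le R(\psi)).
\end{equation}
If $\psi$ is admissible, so is $g^k\psi$ for $k<n$. If $\psi'$ is admissible
too and $\psi'(D_3)\subset D_3$, then $\psi\psi'$ is admissible. Distinct
branches of the same order have disjoint images. Each image contains a ball of
radius $ce^{-LR(\psi)}$, so there are finitely many branches of each order.

\begin{lemma}\label{l.branch}
If $\hat x\in\SH$ and $x_0\in D_1$, then for each $n$ there is an admissible
branch of order $n$ sending $x_0$ to $x_{-n}$.
\end{lemma}

\begin{proof}
There is $c>0$ with the following property. For each regular point $x$, the
inverse branch of $g$ sending $g(x)$ to $x$ is defined on
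$B(g(x),ce^{-2a^+(x)})$, and $|a-a(x)|\le1/2$ on its image. This follows from
the inverse function theorem if $g$ is $C^2$, and from uniform continuity if $g$
is a local diffeomorphism. On that image $|\theta-\theta(x)|\le1$.

Suppose that the branch of order $k-1$ has been built. Its image lies within
distance $4\rho\exp\sum_{j<k}(a(x_{-j})+\frac12)$ of $x_{-k+1}$. As
in~(\ref{e.key}), this is at most $4\rho e^{T'}e^{-2a^+(x_{-k})}$. So the
construction continues if $4\rho e^{T'}<c$. The branches are admissible because
$\sum_{j\le k}\theta(x_{-j})<0$.
\end{proof}

\begin{lemma}\label{l.higher}
If $f$ is $C^\infty$, then admissible branches of order $n$ satisfy
$\|D^s\psi\|\le C_ke^{-5n}$ for $1\le s\le k$, and
$\sup|\det D\psi|\le C\inf|\det D\psi|$.
\end{lemma}

\begin{proof}
Use normal coordinates at the points $g^{n-j}\psi(y)$. The derivative of order
$s\le k$ of the $j$-th inverse step has norm at most $s!\,e^{a_j}A_j^{s-1}$,
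where $A_j=C_ke^{2a_j^+}$. So this step is majorized up to order $k$ by the
series $e^{a_j}t/(1-A_jt)$. The composition of these M\"obius maps is
$$\frac{e^{a_1+\dots+a_n}\,t}{1-At},\qquad
A=\sum_jA_je^{a_1+\dots+a_{j-1}},$$
and $A$ is bounded by~(\ref{e.key}). Since $\|D\log|\det Dg|\|\le Ce^{a}$, the
same sum bounds $\|D\log|\det D\psi|\|$.
\end{proof}

\subsection{The Markov structure}

By~(\ref{e.contr}), each $\psi(D_3)$ has diameter less than $\rho/20$. Let
$\psi,\psi'$ be admissible of orders $n<n'$. Then
\begin{equation}\label{e.nest}
\psi'(D_3)\cap\psi(D_2)\ne\emptyset\quad\Longrightarrow\quad
\psi'=\psi\psi''\ \text{ with }\ \psi''=g^n\psi'.
\end{equation}
Indeed, $\psi''(D_3)$ meets $D_2$ and so lies in $D_3$. The two branches
$\psi'$ and $\psi\psi''$ then agree at one point, hence everywhere.

A connected finite union of sets $\psi(D_2)$ is contained in $\psi_0(D_3)$ for
one of its branches $\psi_0$. To see this, remove a branch $\psi_0$ of minimal
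order. By induction each component of the remaining union lies in some
$\psi'(D_3)$ that meets $\psi_0(D_2)$, and~(\ref{e.nest}) applies.

Let $B$ be the connected component of $D_1\cup\bigcup_\psi\psi(D_2)$ containing
$D_1$. It follows that $B\subset B(z,21\rho/20)$, and
\begin{equation}\label{e.nice}
\psi(D_2)\cap B\ne\emptyset\quad\Longrightarrow\quad\psi(D_2)\subset B.
\end{equation}
We call the admissible branches with $\psi(D_2)\subset B$ \emph{words}. They
map $D_3$ into $D_2$ and form a semigroup. A \emph{letter} is a word that is not
a composition of two words. By~(\ref{e.nest}) and~(\ref{e.nice}), the images of
$B$ under distinct letters are disjoint, so every word is uniquely a composition
of letters.

Let $\Sigma$ be the one-sided full shift on the letters, and $[w]$ the cylinder
of a word $w$. Put
$$\pi(\omega)=\lim_n\omega_0\cdots\omega_n(z)\in B,\qquad
R(\omega)=R(\omega_0),\qquad S=\overline{\pi(\Sigma)}.$$
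Let $\hat B$ be the set of $\hat x$ such that $x_0\in B$ and each $x_{-n}$ is the
image of $x_0$ by an admissible branch of order $n$. For $\hat x\in\hat B$, we
have $\hat g^n\hat x\in\hat B$ exactly when $x_0\in w(B)$ for a word $w$ of order
$n$. So the first return map of $\hat g$ to $\hat B$, on the points that return
infinitely often in both directions, is Borel isomorphic to the two-sided shift
on the letters, with return time $R/N$.

By the formulas of Kac and Abramov, the ergodic measures $\eta'$ of $g$ with
$\hat\eta'(\hat B)>0$ correspond to the ergodic measures $\nu$ of the shift with
$\bar R=\int R\,d\nu<\infty$. Moreover $\hat\eta'(\hat B)=N/\bar R$, and
$\eta=\frac1N\sum_{j<N}f^j_*\eta'$ satisfies
\begin{equation}\label{e.tower}
\eta=\frac1{\bar R}\sum_{j\ge0}(f^j\pi)_*(\nu|\{R>j\}),\qquad
h_\nu+\int\Phi\,d\nu=\bar R\,(F(\eta)-P),
\end{equation}
where $\Phi=(S_R\phi)\circ\pi-RP$.

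We call this structure the \emph{scheme} $(N,T,z)$. A $g$-invariant measure
$\eta$ \emph{charges} it if $\hat\eta(\SH\cap\{x_0\in D_1\})>0$. By
lemma~\ref{l.branch} this implies $\hat\eta(\hat B)>0$. For each $N,T$ we let
$z$ range over a fixed finite set such that the balls $D_1$ cover $M$. By
lemma~\ref{l.pliss}, a measure with $\int\theta\,d\eta<0$ charges one of these
finitely many schemes.

\begin{proposition}\label{p.gibbs}
A scheme is charged by at most one ergodic equilibrium state $\mu'$ of $g$. The
corresponding measure $\nu$ satisfies, for all words $w$ and all $x\in w(D_3)$,
\begin{equation}\label{e.gibbs}
C^{-1}\le\frac{\nu[w]}{\exp(S_{R(w)}\phi(x)-R(w)P)}\le C.
\end{equation}
Furthermore $B\cap\supp\mu'\subset S\subset\supp\mu'$.
\end{proposition}

\begin{proof}
By~(\ref{e.contr}), $\Phi$ has exponentially decreasing variations.
By~(\ref{e.tower}), its pressure on every finite subalphabet is at most $0$.
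Hence so is its Gurevich pressure~\cite{S1}, and $\sup\Phi<\infty$. On the other
hand $h_\nu+\int\Phi\,d\nu=0$. On a full shift, such a potential has at most one
equilibrium measure, and that measure is Gibbs~\cite{BS,S2}. This
gives~(\ref{e.gibbs}), and so $S\subset\supp\mu'$.

A $\mu'$-typical point of $B$ lies in $\psi(B)$ for admissible branches of
arbitrarily large order. These are words by~(\ref{e.nice}), so the point belongs
to $S$.
\end{proof}

In view of~(\ref{e.NT}), every ergodic equilibrium state of $f$ charges some
scheme. In particular, \emph{there are at most countably many of them}.

\section{Non-concentration of the equilibrium states}

\textbf{Standing hypothesis of this section.} The map $f$ is $C^\infty$, and
(H1) and (H2) hold.

\medskip
Fix an ergodic equilibrium state $\mu$ and a scheme charged by it. Let $\mu'$
and $\nu$ be as in proposition~\ref{p.gibbs}. We identify $D_3$ with a Euclidean
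ball through $\exp_z$.

First, \emph{no non-empty relatively open subset of $S$ lies in a $C^1$
hypersurface}. Otherwise, by proposition~\ref{p.gibbs}, there are a hypersurface
$Y$ and an open set $V\subset B$ with $\mu'(V)>0$ and $V\cap\supp\mu'\subset Y$.
One of the finitely many closed sets $f^j(\supp\mu')$ contains a non-empty
relatively open subset of $\supp\mu$. An $f^j_*\mu'$-typical point of that
subset is sent into $V$ by some $f^n$ with $n+j\equiv0 \pmod N$, and $f^n$ is a
local diffeomorphism there. Near this point $\supp\mu\subset f^{-n}(Y)$,
contrary to (H2).

For $n_0\ge1$ put
$$\Omega=\{\omega:R(\omega_0\cdots\omega_{n-1})\le2\bar Rn\text{ for all }
n\ge n_0\},\qquad\lambda=\pi_*(\nu|\Omega).$$
Then $\nu(\Omega)\to1$ as $n_0\to\infty$. The exponents in the next two lemmas
do not depend on $n_0$, although the meaning of ``small $\ep$'' does.

\begin{lemma}\label{l.hyper}
There are $k\ge2$ and $0<\beta\le1$ such that, for all small $\ep$,
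$$\lambda\{|u|\le\ep\}\le\ep^\beta$$
for every function $u$ with $\|u\|_{C^k(D_2)}\le\ep^{-\beta}$ and $|Du|\ge1$ on
$D_2$.
\end{lemma}

\begin{proof}
Fix $k\ge L\bar R+2$ and write $\|\cdot\|$ for the norm of $C^k(D_2)$.

\emph{Step 1: functions that are small on $S$ decay fast.} For each $\ep_1>0$
there is $\ep_2>0$ such that, if $\|v\|\le1$ and $\sup_S|v|\le\ep_2$, then all
derivatives of $v$ of order less than $k$ are at most $\ep_1$ on $S$. If not,
compactness gives a $C^{k-1}$ function that vanishes on $S$ and has a derivative
of order at most $k-1$ that does not. Consider such a derivative of least order.
Some derivative of the preceding order is then a $C^1$ function vanishing on
$S$, with non-zero gradient at a point of $S$. This was excluded above.

Let $w$ have $\ell$ letters, and take $\ep_1=e^{-5k\ell}$. The set $w(D_2)$
meets $S$ and has diameter at most $Ce^{-5\ell}$. By Taylor's formula, a
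function $v$ as above satisfies $\|D^sv\|\le Ce^{-5(k-s)\ell}$ on $w(D_2)$, for
$0\le s\le k$. In the derivatives of $v\circ w$, the term $D^sv$ is multiplied
by $s$ derivatives of $w$, each at most $Ce^{-5\ell}$ by lemma~\ref{l.higher}.
Therefore
\begin{equation}\label{e.dich}
\begin{array}{ll}
\|v\circ w\|\le C\|v\|&\text{for every }v,\\[2pt]
\|v\circ w\|\le Ce^{-5k\ell}\|v\|&\text{if }\sup_S|v|\le\ep_2\|v\|.
\end{array}
\end{equation}
Here $C$ does not depend on $\ell$. Fix $\ell$ with $C\le e^\ell$; this fixes
$\ep_2$.

\emph{Step 2: the second case cannot occur too often.} Let $n\ge n_0$ be large,
$J=\lfloor n/\ell\rfloor$, and suppose $\|u\|\le e^n$ and $|Du|\ge1$. For
$\omega\in\Sigma$ put $u_j=u\circ\omega_0\cdots\omega_{j\ell-1}$. Call $j$
\emph{visible} if $\sup_S|u_j|>\ep_2\|u_j\|$. This depends only on the first
$j\ell$ letters. If $\omega\in\Omega$, the bound $|Du|\ge1$ gives
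\begin{equation}\label{e.lower}
\|u_j\|\ge ce^{-2L\bar Rn}\qquad(0\le j\le J).
\end{equation}
If at least half of the indices $j<J$ were not visible, (\ref{e.dich}) would
give $\|u_J\|\le e^{2n-5k(n-\ell)/2}$. By the choice of $k$ this
contradicts~(\ref{e.lower}). So at least $J/2$ indices $j<J$ are visible.

\emph{Step 3: each visible index costs a definite probability.} By compactness
of $S$, there are $q$ and finitely many words $w'$ of $q\ell$ letters such that
each ball $B(y,\ep_2/2)$, $y\in S$, contains one of the sets $w'(D_2)$. If $j$
is visible, one of these words satisfies $|u_j|\ge\ep_2\|u_j\|/2$ on $w'(D_2)$.
By~(\ref{e.gibbs}), given the first $j\ell$ letters, the next $q\ell$ letters
spell this word with probability at least some fixed $p>0$. If that happens for
some $j<J$ and $\omega\in\Omega$, then~(\ref{e.lower}) gives
$|u(\pi\omega)|>e^{-An}$, where $A=2L\bar R+1$.

For $\omega\in\Omega$, some residue class modulo $q$ contains at least $J/2q$
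visible indices. The trials attached to one class involve disjoint blocks of
letters. Hence
$$\lambda\{|u|\le e^{-An}\}\le q(1-p)^{J/2q}.$$
The lemma follows with $n=\lfloor|\log\ep|/A\rfloor$ and $\beta$ small.
\end{proof}

In appendix I this estimate is extended to semi-algebraic sets, with an exponent
that does not depend on their degree. That uniformity is essential in the next
lemma.

\begin{lemma}\label{l.sard}
There are $r\ge2$ and $\beta''>0$ such that, for each $A$ and all small $\ep$,
every map $G:[0,1]^d\to\real^d$ with $\|G\|_{C^r}\le A$ satisfies
$$\lambda\big(\SN_\ep(G\{|\det DG|\le\ep\})\big)\le\ep^{\beta''}.$$
\end{lemma}

\begin{proof}
Divide $[0,1]^d$ into $C\ep^{-d/(r-1)}$ cubes of side at most $\ep^{1/(r-1)}$.
On each cube, $G$ is within $C\ep$ in the $C^1$ norm of a Taylor polynomial $Q$
of degree $r-1$. Let $E$ be the image by $Q$ of the part of the cube where
$|\det DQ|\le C\ep$. This set is semi-algebraic, with complexity bounded in
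terms of $r$ and $d$, and has volume at most $C\ep$. So it lies within
$C\ep^{1/d}$ of $\partial E$, which is semi-algebraic and has empty interior.

By lemma~\ref{l.semi}, the measure in the statement is at most
$C\ep^{-d/(r-1)}\ep^{\beta'/d}$, where $\beta'$ does not depend on $r$. Choose
$r$ with $d/(r-1)<\beta'/2d$, and take $\beta''=\beta'/3d$.
\end{proof}

We now turn this into a loss of pressure. Embed $M$ isometrically in a Euclidean
space. Let $\SC^r$ be the set of $C^r$ maps $G:[0,1]^d\to M$ with
$\|D^sG\|\le1$ for $1\le s\le r$, and put
$$E_t(G)=G\{|\det DG|\le e^{-t}\}.$$
A \emph{$(t,\delta)$-cover} is a finite cover by sets $A$ of $d_t$-diameter less
than $\delta$. Its \emph{weight} is $\sum_A\exp\sup_A(S_t\phi-tP)$.

\begin{proposition}\label{p.loss}
There are $\gamma>0$ and $r$, depending on $\mu$, with the following property.
For all $\kappa,\delta>0$ and all large integers $t$, there is an open set $U$
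with $\mu(U)>1-\kappa$ such that, for every $G\in\SC^r$, the set $U\cap E_t(G)$
has a $(t,\delta)$-cover of weight at most $e^{-\gamma t}$.
\end{proposition}

\begin{proof}
Fix $\tau>0$ with $3\tau\|\phi-P\|_\infty<\chi\beta''/4$. Consider the maps
$\zeta=f^j\psi$, where $\psi$ is a letter and $0\le j<R(\psi)$. Choose finitely
many of them so that $\sum\nu[\psi]/\bar R>1-\kappa/2$, the sum being over the
chosen pairs $(\psi,j)$.

Let $\SF$ be the set of words $w$ of $\lfloor(1+2\tau)t/\bar R\rfloor$ letters
such that
$$(1+\tau)t\le R(w)\le(1+3\tau)t,\qquad\nu([w]\cap\Omega)\ge\nu[w]/2.$$
If $n_0$, and then $t$, are large, the cylinders of $\SF$ have total measure as
close to $1$ as we wish. By~(\ref{e.tower}), the union $U$ of the open sets
$\zeta w(B)$, $w\in\SF$, then has $\mu(U)>1-\kappa$.

By~(\ref{e.contr}), each $\zeta w(B)$ has $d_t$-diameter at most
$Ce^{-\chi\tau t}<\delta$. By~(\ref{e.gibbs}), its weight is at most
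$Ce^{\chi\beta''t/4}\nu[w]$.

Suppose that $\zeta w(B)$ meets $E_t(G)$, where $\zeta=f^j\psi$. Let $\tilde G$
be $f^{R(\psi)-j}G$ followed by a fixed smooth map $M\to\real^d$ extending the
chart of $D_3$. The $C^r$ norm of $\tilde G$ is bounded independently of $G$ and
$t$. The set $w(B)$ meets $\tilde G\{|\det D\tilde G|\le Ce^{-t}\}$ and has
diameter at most $Ce^{-\chi t}$. Lemma~\ref{l.sard}, with $\ep=e^{-\chi t/2}$,
shows that for each $\zeta$ these words satisfy
$\sum\nu[w]\le2e^{-\chi\beta''t/2}$. So we may take $\gamma=\chi\beta''/5$.
\end{proof}

\section{Recurrence to the critical set}

\textbf{Standing hypothesis of this section.} We are in the setting of
theorem~\ref{t.B}.

\medskip
Put $b=-\log|\det Df|$, so that $b\ge-dL$.

\begin{proposition}\label{p.ui}
Let $\eta_k$ be ergodic expanding measures with $F(\eta_k)\to P$ and
$\eta_k\to\eta$. Then $\eta$ is an equilibrium state, and
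\begin{equation}\label{e.ui}
\lim_{t\to\infty}\limsup_{k\to\infty}\int(b-t)^+d\eta_k=0.
\end{equation}
Moreover, let $N,T$ be arbitrary, and let $\eta_k'\le N\eta_k$ be $g$-invariant
probabilities converging to $\eta'$. Then
$\int\theta\,d\eta_k'\to\int\theta\,d\eta'$.
\end{proposition}

\begin{proof}
The first assertion is lemma~\ref{l.usc} of appendix III. The last one follows
from~(\ref{e.ui}), since $\min\{\theta,t\}$ is continuous and
$\theta\le C+2\sum_{j<N}b^+\circ f^j$. For a local diffeomorphism~(\ref{e.ui})
is trivial, so suppose that $f$ has critical points.

\emph{Step 1: reduction.} On the natural extension of $f$ put
$$W(\hat x)=\sup_{i\ge0}\sum_{j=1}^ib(x_{-j}).$$
It is finite $\hat\eta_k$-almost everywhere because $\int b\,d\eta_k<0$. We have
$W\circ\hat f=(W+b)^+$. Considering the cases $W\le t$ and $W>t$, we get
$$(W\circ\hat f-t)^+-(W-t)^+\ge(b-t)^+-dL\,1_{\{W>t\}}.$$
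The left side is an integrable coboundary. Hence
$\int(b-t)^+d\eta_k\le dL\,\hat\eta_k(W>t)$. It is therefore enough to find, for
each $\kappa>0$, some $t$ with $\limsup_k\hat\eta_k(W>t)\le5\kappa$.

\emph{Step 2: the constants.} The measure $\eta$ is a countable convex
combination of ergodic equilibrium states. Apply proposition~\ref{p.loss} to
finitely many of them with total mass greater than $1-\kappa$. Let $\gamma$ be
half the smallest of the resulting constants, and put $\ep=\kappa\gamma$. Choose
$r$ large enough for these measures and for lemma~\ref{l.yomdin} of appendix II.
Then choose $\delta$ small and $t$ large, so that:
\begin{itemize}
\item[(i)] $M$ has a $(t,\delta)$-cover $\mathcal A_0$ of weight at most
$e^{\ep t}$;
\item[(ii)] there is an open set $U$ with $\eta(U)>1-2\kappa$ such that each
$U\cap E_t(G)$, $G\in\SC^r$, has a $(t,\delta)$-cover $\mathcal A_1(G)$ of
weight at most $e^{-\gamma t}$;
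\item[(iii)] lemma~\ref{l.yomdin} holds with a constant $C\le e^{\ep t}/2$.
\end{itemize}

\emph{Step 3: a weighted tree.} Its nodes of depth $n$ are maps
$\varphi:[0,1]^d\to M$ such that $G=f^{nt}\varphi\in\SC^r$ and
$\|D(f^j\varphi)\|\le1$ for $j\le nt$. The nodes of depth $0$ are finitely many
maps whose images cover $M$, each with weight $1$.

A node $\varphi$ has children of types $0$ and $1$. For type $0$ take
$A\in\mathcal A_0$, and for type $1$ take $A\in\mathcal A_1(G)$. The children
are the maps $\varphi\tau$, where $\tau$ is given by lemma~\ref{l.yomdin} for
$G$ and $A$. The weight of a child of type $i$ is the weight of $\varphi$
multiplied by
$$\exp\big(\sup\nolimits_A(S_t\phi-tP)+i\gamma t\big).$$
By (i)--(iii), the total weight at depth $n$ is at most $Ce^{3\ep nt}$.

Each $x\in M$ can be followed down the tree, along nodes whose images contain
it. Suppose $x=\varphi(y)$ with $\varphi$ of depth $n$. A child of type $0$ is
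always available. Suppose that $f^{nt}x\in U$ and that
$|\det Df^i(f^{nt-i}x)|\le e^{-t}$ for some $i\le nt$. Since
$\|D(f^{nt-i}\varphi)\|\le1$, we get $|\det DG(y)|\le e^{-t}$. Thus
$f^{nt}x\in U\cap E_t(G)$, and we choose a child of type $1$.

\emph{Step 4: the entropy bound.} Fix $k$ and put
$p_k=\hat\eta_k\{x_0\in U,\ W>t\}$. For $\hat\eta_k$-almost every $\hat x$ we
have $S_nb(x_0)\to-\infty$. So for large $n$ the supremum defining
$W(\hat f^n\hat x)$ is attained at some $i\le n$. By Birkhoff's theorem for
$\hat f^t$, type $1$ has lower frequency at least $p_k$ on a set of positive
measure.

By Egorov's theorem, a set of positive $\eta_k$-measure is then covered by nodes
of depth $n$ whose weights are at least
$\exp nt(\int\phi\,d\eta_k-P+\gamma p_k-o(1))$. The number of such nodes is at
most
$$\exp nt\Big(P-\int\phi\,d\eta_k+3\ep-\gamma p_k+o(1)\Big).$$
For each $\delta'>0$, the image of a node is covered by $C(\delta')$ sets of
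$d_{nt}$-diameter less than $\delta'$. The Brin--Katok formula~\cite{BK} now
gives
$$F(\eta_k)\le P+3\ep-\gamma p_k.$$
Hence $\limsup p_k\le3\kappa$. Since $U$ is open,
$\liminf\eta_k(U)\ge1-2\kappa$. So $\limsup\hat\eta_k(W>t)\le5\kappa$.
\end{proof}

\section{Proof of the theorems~\ref{t.A} and~\ref{t.B}}

\subsection{A criterion for uniqueness}

The next lemma plays the role of a homoclinic relation.

\begin{lemma}\label{l.connect}
Consider two schemes with the same $N$ and $T$, charged by ergodic equilibrium
states $\mu_1'$ and $\mu_2'$ of $g$. Suppose that for $\{i,j\}=\{1,2\}$ some
iterate of $g$ has an inverse branch $h_i:V_i\to B_j$, where $V_i$ is an open
set meeting $S_i$. Then $\mu_1'=\mu_2'$.
\end{lemma}

\begin{proof}
Shrink $V_i$ so that $\theta$ is bounded along the orbit segments given by
$h_i$. Choose a word $v_i$ of scheme $i$ whose image lies in $V_i$. The sum of
$\theta-1$ along $v_i$ is negative and bounded away from zero on
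$\overline{D_2}$. After replacing $v_i$ by a high power, this sum outweighs
every partial sum along $h_i$. Then, for every word $w$ of scheme $2$,
$$\tilde w=h_2\,v_2\,w\,h_1\,v_1$$
is a word of scheme $1$. By~(\ref{e.gibbs}), $\nu_1[\tilde w]\ge c\,\nu_2[w]$.
As $w$ ranges over the words of $n$ letters, the cylinders $[\tilde w]$ are
disjoint.

Let $\xi$ be a continuous function. For large $n$, the $g$-average of $\xi$
along $w$, and so along $\tilde w$, is close to $\int\xi\,d\mu_2'$ for a family
of words of $\nu_2$-measure at least $1/2$. So on a set of $\nu_1$-measure at
least $c/2$, the average of $\xi$ at some time larger than $n$ is close to
$\int\xi\,d\mu_2'$. These averages converge $\nu_1$-almost everywhere to
$\int\xi\,d\mu_1'$. Hence the two integrals are equal.
\end{proof}

\subsection{Proof of theorem~\ref{t.B}}

We use the following results of Young~\cite{Y}. Consider a tower with integrable
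height $R$ over a Gibbs measure $\nu$ of a full shift, and let $p=\gcd R$. The
$p$-th iterate of the tower map is mixing on the union of the levels divisible
by $p$. If $\nu\{R>n\}$ decays exponentially, this iterate has exponential decay
of correlations and satisfies the central limit theorem, for observables that
are H\"older in the symbolic metric. By~(\ref{e.contr}), H\"older functions on
$M$ lift to such observables.

\medskip
\emph{Finiteness.} Suppose that $\mu_k$ are distinct ergodic equilibrium states,
with $\mu_k\to\eta$. By proposition~\ref{p.ui}, $\eta$ is an equilibrium state.
Choose $N,T$ with $\int\theta\,d\eta<0$. By the same proposition,
$\int\theta\,d\mu_k<0$ for large $k$. So infinitely many $\mu_k$ charge the same
scheme, contrary to proposition~\ref{p.gibbs}.

By~(\ref{e.tower}) and Young's theorem, each ergodic equilibrium state is the
average of the iterates of a measure that is mixing for some power of $f$. So
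there are $p_0$ and a finite set $\SE$ such that, for each multiple $N$ of
$p_0$, the ergodic equilibrium states of $f^N$ are the elements of $\SE$, and
they are mixing. By~(\ref{e.NT}) we can fix such an $N$, and $T$, so that
$\int\theta\,d\mu'<0$ for all $\mu'\in\SE$.

\medskip
\emph{Exponential tails.} Let $\mu_1'\in\SE$ charge scheme $1$, with Gibbs
measure $\nu$. Suppose that $\nu\{R=n\}$ does not decay exponentially. Then
there are $n_k\to\infty$ such that $Z_k=\nu\{R=n_k\}$ satisfies
$\frac1{n_k}\log Z_k\to0$.

Consider the Bernoulli measure that gives probability $\nu[\psi]/Z_k$ to each
letter with $R(\psi)=n_k$. Let $\eta_k'$ and $\eta_k$ be the corresponding
ergodic measures of $g$ and $f$. They are expanding by~(\ref{e.contr}).
By~(\ref{e.tower}) and~(\ref{e.gibbs}),
\begin{equation}\label{e.escape}
F(\eta_k)\ge P+\frac{\log Z_k-C}{n_k}\to P,\qquad
\hat\eta_k'(\hat B_1)=\frac N{n_k}\to0.
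\end{equation}
Pass to a subsequence with $\eta_k'\to\eta'$. By proposition~\ref{p.ui},
$\eta'$ is a convex combination of elements of $\SE$, and
$\int\theta\,d\eta_k'\to\int\theta\,d\eta'<0$. Lemma~\ref{l.pliss} gives
$\int I\,d\hat\eta_k'\to\int I\,d\hat\eta'$.

For an open set $O$, the function $I1_{O^c}$ is upper semicontinuous. Therefore
$\liminf\int_OI\,d\hat\eta_k'\ge\int_OI\,d\hat\eta'$. Taking $O=\{x_0\in D_1\}$
and using lemma~\ref{l.branch}, we conclude that
\begin{equation}\label{e.tight}
\liminf_k\hat\eta_k'(\hat B)>0\quad\text{for each scheme $(N,T,z)$ charged by
$\eta'$.}
\end{equation}

Let $\mu_2'\in\SE$ be a component of $\eta'$, and let it charge scheme $2$. For
large $k$, a typical orbit of $\hat\eta_k'$ visits both $\hat B_1$ and
$\hat B_2$ infinitely often. A visit to $\hat B_j$, followed much later by a
visit to $\hat B_i$, gives an admissible branch of scheme $i$ whose image lies
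in the open set $B_j$. So $\mu_2'=\mu_1'$ by lemma~\ref{l.connect}. Then $\eta'$
charges scheme $1$, and~(\ref{e.tight}) contradicts~(\ref{e.escape}).

Thus the tails are exponential, and Young's theorem gives the first part of
theorem~\ref{t.B}.

\medskip
\emph{Uniqueness.} Under the additional hypothesis, any two elements of $\SE$
satisfy $g^n(B_j)=M$ for large $n$, and $g$ has no critical points. By
lemma~\ref{l.connect}, $\SE$ has a single element, which is therefore
$f$-invariant. Exponential decay and the central limit theorem pass from $f^p$
to $f$ on considering $u\circ f^j$ and $S_pv$. \qed

\subsection{Proof of theorem~\ref{t.A}}

The idea of the next lemma is that extra excursions would raise the pressure. It
goes back to the one-dimensional arguments of~\cite{IR,LR}.

\begin{lemma}\label{l.full}
Assume (H1) and topological exactness. If an ergodic equilibrium state $\mu'$ of
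$g$ charges a scheme, then $\supp\mu'=X$ and $B\subset S$.
\end{lemma}

\begin{proof}
Replacing $f$ by $g$, we may suppose $N=1$. There is a word, so
$B\subset f^n(B)$ for some $n\ge1$, and hence $B\subset X$. By
proposition~\ref{p.gibbs} it suffices to prove $\supp\mu'=X$.

Suppose that some $y\in X$ is at distance $3\ep>0$ from $\supp\mu'$. Put
$V=X\cap B(y,\ep)$. By~(\ref{e.contr}), there is a small ball $V'\subset B$
centered in $S$ such that $f^jw(V')\subset\SN_\ep(\supp\mu')$ for all words $w$
and all $j\le R(w)$. Choose $q$ with $f^q(V)=f^q(V')=X$. For each $x\in X$ fix
points $x'\in V\cap f^{-q}(x)$ and $x''\in V'\cap f^{-q}(x')$, and define
$T_w(x)=w(x'')\in X$. This is a preimage of $x$ of order $n(w)=R(w)+2q$, and
by~(\ref{e.gibbs})
$$\exp\big(S_{n(w)}\phi(T_wx)-n(w)P\big)\ge c\,\nu[w].$$
The sum of $\nu[w]$ over all words diverges. So there are $s>0$ and a finite
family $\SF$ of words, whose orders are congruent modulo $q$, such that
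\begin{equation}\label{e.super}
\sum_{w\in\SF}c\,\nu[w]\,e^{-sn(w)}>1.
\end{equation}

Fix $x\in X$ and consider the points $T_{w_l}\cdots T_{w_1}(x)$ with $w_i\in\SF$
and $\sum n(w_i)=n$. We claim that they are $(n,\ep')$-separated, for some
$\ep'$ independent of $n$. Look at the first words $w\ne w'$ at which two
sequences differ. If $R(w)=R(w')$, the points $w(x'')$ and $w'(x'')$ are
uniformly separated, because $\SF$ is finite. If $R(w)<R(w')$, then
$R(w')\ge R(w)+q$. So the first backward orbit makes its next visit to $V$ while
the second one is still following $w'$, within $\ep$ of $\supp\mu'$. This proves
the claim.

Let $Z_n$ be the sum of $e^{S_n\phi}$ over these points. By~(\ref{e.super}),
$\sum_nZ_ne^{-n(P+s)}$ diverges. But $\limsup\frac1n\log Z_n\le P$ by the
definition of pressure, a contradiction.
\end{proof}

So every ergodic equilibrium state has support $X$. A non-empty relatively open
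subset of $X$ has an iterate containing $B$, and therefore has positive volume.
Thus (H2) holds, and theorem~\ref{t.B} applies.

For two elements of $\SE$ we have $g^n(B_j)=X\supset B_i$ for some $n$, and
$B_i\subset S_i$. The open set $B_i$ contains a regular value of $g^n$, by
Sard's theorem if $f$ has critical points. So lemma~\ref{l.connect} shows that
$\SE$ has a single element, and we conclude as before. \qed

\subsection{Proof of corollary~\ref{c.C}}

An ergodic measure with $F(\eta)$ close to $P$ has entropy larger than $\Gamma$.
It is expanding by Ruelle's inequality. Together with lemma~\ref{l.usc}, this
gives (H1).

Suppose that $f$ is $C^\infty$ and that (H2) fails for $\mu$ in an open set $V$.
Take a scheme charged by $\mu$. By~(\ref{e.tower}), $V$ contains $f^jw(D_3)$ for
some word $w$ and some $j<R(w)$. So $S$ is a compact subset of a $C^1$
hypersurface, and $\operatorname{vol}\SN_s(S)\le Cs$.

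Consider the words with $R(w)=n$, and put $l(w)=\sup\|Dw\|\in[e^{-Ln},1]$. The
sets $w(D_3)$ are disjoint, and each lies in $\SN_{Cl(w)}(S)$. By
lemma~\ref{l.higher} and the identity $\|A^{-1}\|=\|\Lambda^{d-1}A\|/|\det A|$,
$$\operatorname{vol}w(D_3)\ge c\,l(w)/\sup\|\Lambda^{d-1}Df^n\|.$$
Sorting the values $l(w)$ into dyadic intervals, we find at most
$Cn\sup\|\Lambda^{d-1}Df^n\|$ such words. By~(\ref{e.gibbs}) and
$P>\sup\phi+\Gamma$, the series $\sum_w\nu[w]$ converges, which is absurd. \qed

\section{Final comments}

\subsection{Spectral gap}\label{s.gap}

For a local diffeomorphism put $\SL v(x)=\sum_{f(y)=x}e^{\phi(y)-P}v(y)$.

\begin{proposition}
Let $f$ be a topologically exact $C^1$ local diffeomorphism satisfying (H1). For
all small $\alpha>0$, the operator $\SL$ on $C^\alpha(M)$ has $1$ as a simple
eigenvalue, and the rest of its spectrum lies in a smaller disc. In the decay of
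correlations, $\|u\|_\infty$ can be replaced by $\|u\|_{L^1(\mu)}$.
\end{proposition}

\begin{proof}
Let $\mu$ be the equilibrium state, and choose $N$ with $\int a\,d\mu<0$. Put
$\phi_\alpha=S_N\phi-NP+\alpha a$ and
$$Q(\alpha)=\limsup_n\frac1n\log\sup_x\sum_{g^n(y)=x}
\exp\sum_{j<n}\phi_\alpha(g^jy).$$
The sets $g^{-n}(x)$ are $(n,\delta)$-separated for a fixed $\delta$. The proof
of the variational principle~\cite[Theorem 9.10]{W} gives a $g$-invariant
measure $\eta_\alpha$ with
$$Q(\alpha)\le h_{\eta_\alpha}(g,\SP)+\int\phi_\alpha\,d\eta_\alpha$$
for every finite partition $\SP$ of diameter less than $\delta$ whose boundary
has measure zero. In particular $Q(0)\le0$.

Suppose that $Q(\alpha_k)\ge0$ for some positive $\alpha_k\to0$. Then
$\int a\,d\eta_{\alpha_k}\ge0$. Taking one partition that suits all these
measures and a limit of them, we see that the limit is an equilibrium state of
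$g$. So it equals $\mu$, a contradiction.

Thus $Q(\alpha)<0$ for small $\alpha>0$. Fix a large $n$ and pair the preimages
of sufficiently close points. This gives
$|\SL^{Nn}v|_\alpha\le\frac12|v|_\alpha+C\|v\|_\infty$ for the H\"older
seminorm. By Hennion's theorem~\cite{H}, the essential spectral radius is less
than $1$. The spectral radius is $1$, because $Q(0)\le0$ and
$\sum_n\SL^n1(z)\ge c\sum_w\nu[w]=\infty$.

By positivity there is a fixed function $h\ge0$, $h\ne0$, and $h>0$ by
exactness. So the powers of $\SL$ are bounded on $C^0$, and there are no
peripheral Jordan blocks. Suppose $\SL v=e^{is}v$, and let $|v/h|$ be maximal at
$x$. Then $v/h=e^{ins}(v/h)(x)$ on $f^{-n}(x)$. These sets become dense as
$n\to\infty$, so $v/h$ is constant.

Finally, let $m$ be the fixed measure of $\SL^*$ with $\int h\,dm=1$. The
invariant measure $hm$ has Jacobian $e^{P-\phi}(h\circ f)/h$. Its entropy is at
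least the integral of the logarithm of this Jacobian, so $hm=\mu$. The last
assertion follows from the uniform exponential convergence of $\SL^n(hv)/h$.
\end{proof}

\subsection{Necessity of the condition on the supports}\label{s.example}

\begin{proposition}
There are a $C^\infty$ map of the sphere and a $C^\infty$ potential satisfying
(H1), with infinitely many ergodic equilibrium states. There is another such
pair having a mixing equilibrium state without exponential decay of
correlations.
\end{proposition}

\begin{proof}
Work on the Riemann sphere. For $n\ge10$, let $B_n$ be the closed disc with
center $q_n=3/2+i/n$ and radius $\ep_n=1/(10n^2)$.

There are smooth maps $h_n:\mathbb C\to B(0,2)$, supported in the unit disc and
with $C^r$ norms bounded in $n$, with the following property. The preimage of
$\bigcup_{j\in\mathbb Z,\,l\ge10}2^jB_l$ consists of two discs of radius $1/10$,
each mapped onto $B_n$ by a similarity. To build them, take on $|z|\le1/2$ a map
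$K$ that sends two such discs onto the closed unit disc with opposite
orientations, sends the rest into $1<|w|<3$, and equals $2$ near $|z|=1/2$. It
exists because the two degrees cancel. Put $h_n=q_n+\ep_nK$ there. As $|z|$
increases to $1$, let $h_n$ move horizontally to $\operatorname{Re}w=1.6$, then
along a circle about $0$ to the negative real axis, and then along that axis to
$0$.

Consider one of two directed graphs on $\{n\ge10\}$. The first has two loops at
each vertex. The second has the edges $n\to n+1$ and $n\to10$. For each edge
$n\to n'$ choose a disc $B(c,\ep_n/4)\subset B_n$, these discs being disjoint.
On it put
$$f(z)=2^{-n}h_{n'}\big(4(z-c)/\ep_n\big).$$
Put $f=0$ on the rest of $B(3/2,0.2)$. The $C^r$ norm of $f$ on $B_n$ is
$O(2^{-n}n^{2r})$, so $f$ is smooth at $3/2$. Extend $f$ smoothly so that:
\begin{itemize}
\item $f(z)=2z$ for $|z|\le1$, and $|f|\ge2$ for $1\le|z|\le1.1$;
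\item $f$ maps $B(3/2,0.3)\setminus B(3/2,0.2)$ into $[-\infty,0]$;
\item $f=\infty$ elsewhere.
\end{itemize}
Let $\phi$ equal $0$ on the closed unit disc, $-\log4$ on $B(3/2,0.2)$, and $-1$
at $\infty$.

An orbit that does not end at $0$ or $\infty$ visits $\bigcup B_n$ infinitely
often. The return map has four branches on each $B_n$, two for each edge. They
are uniformly expanding similarities, with return time $n+1$. So every ergodic
measure other than $\delta_\infty$ is expanding. The return map has entropy at
most $\log4$, so $P=0$ and (H1) holds. The equilibrium states include $\delta_0$
and the measures that choose the four branches with equal probabilities.

For the first graph there is one such measure for each $n$.

For the second graph there is one such measure $\mu$, and $\mu(B_n)=c2^{-n}$.
It is mixing, since $11$ and $23$ are return times to $B_{10}$. Let $v$ equal
$1$ on $B_n$ and vanish outside $B(q_n,2\ep_n)$, with Lipschitz norm $O(n^2)$.
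Let $u=1_{B_{2n}}$ and $t=\sum_{j=n}^{2n-1}(j+1)\ge n^2$. Then
$$\int(u\circ f^t)v\,d\mu-\int u\,d\mu\int v\,d\mu\ge c4^{-n}-c^28^{-n},$$
which is incompatible with exponential decay in $t$.
\end{proof}

\section{Appendix I: a semi-algebraic lemma}

The \emph{complexity} of a semi-algebraic set is a bound on the number and the
degrees of the polynomials defining it. We use cylindrical decomposition and the
Tarski--Seidenberg theorem~\cite{BCR}. The derivative estimate below is the one
used in the Yomdin--Gromov lemma~\cite{G}.

\begin{lemma}\label{l.semi}
Let $\lambda$ be as in lemma~\ref{l.hyper}. There is $\beta'>0$, depending only
on $k$, $\beta$ and $d$, with the following property. For each bound on the
complexity and all small $\ep$, every semi-algebraic set $Z\subset\real^d$ with
empty interior satisfies $\lambda(\SN_\ep(Z))\le\ep^{\beta'}$.
\end{lemma}

\begin{proof}
We prove by induction on $p\le d$ that
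$\lambda(\SN_\ep(Z)\times\real^{d-p})\le\ep^{\beta_p}$ for
$Z\subset\real^p$ with empty interior. The case $p=0$ is vacuous. Since $\rho$
is small, we may suppose $Z\subset[-1,1]^p$.

There is a closed semi-algebraic set $Z'\subset\real^{p-1}$, with empty interior
and bounded complexity, such that the following holds. Over each component of
its complement, $Z$ is a union of boundedly many graphs of $C^{k+1}$ functions
$\xi$ with $|\xi|\le1$. Each partial derivative of $\xi$ of order at most $k+1$
is everywhere positive, everywhere negative or identically zero there.

Suppose that $|h|\le A$ on an interval and that $h'$ and $h''$ do not change
sign. Then $|h'|$ is monotone, so $|h'|\le2A/s$ at distance $s$ from the
endpoints. Let $Q\subset\real^{p-1}$ be a cube of side $\varrho$ whose
concentric enlargement $4Q$ misses $Z'$. Applying this estimate repeatedly along
coordinate lines gives $\|D^j\xi\|\le C\varrho^{-j}$ on $3Q$ for $j\le k$. With
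a cutoff function we get a globally defined $\tilde\xi$, equal to $\xi$ on $2Q$,
such that $\|\tilde\xi\|_{C^k}\le C\varrho^{-k}$.

Take $\varrho=\ep^{\beta/(4k+4d)}$. A point of $\SN_\ep(Z)$ lying over $Q$
satisfies
$$|x_p-\tilde\xi(x_1,\dots,x_{p-1})|\le C\ep/\varrho\le\ep^{1/2}$$
for one of these functions. Lemma~\ref{l.hyper} applies to $u=x_p-\tilde\xi$,
and gives measure at most $\ep^{\beta/2}$. At most $C\varrho^{-d}$ cubes of a
grid are relevant, and the remaining points lie over $\SN_{C\varrho}(Z')$. Hence
$$\lambda(\SN_\ep(Z)\times\real^{d-p})\le
C\varrho^{-d}\ep^{\beta/2}+(C\varrho)^{\beta_{p-1}}.$$
The complexity affects only the constants $C$ and the threshold for $\ep$. This
completes the induction.
\end{proof}

\section{Appendix II: Yomdin's reparametrizations}

Write $|G|_r=\max_{1\le s\le r}\sup\|D^sG\|$. We quote the Yomdin--Gromov
lemma~\cite{Yo,G}. There is $K=K(r,d,D)$ such that, if $G:[0,1]^d\to\real^D$ is
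$C^r$ with $\|D^rG\|\le A$ and $A\ge1$, then the preimage of any unit ball is
covered by the images of at most $KA^{d/r}$ maps $\tau:[0,1]^d\to[0,1]^d$ with
$|\tau|_r\le1$ and $|G\tau|_r\le1$. The following consequence is standard.

\begin{lemma}\label{l.yomdin}
Let $f$ be $C^\infty$, $\ep>0$ and $r>dL/\ep$. There are $\delta,C>0$ with the
following property. For all $t\ge1$, all $G\in\SC^r$ and all sets $A$ of
$d_t$-diameter less than $\delta$, the set $G^{-1}(A)$ is covered by the images
of at most $Ce^{\ep t}$ maps $\tau:[0,1]^d\to[0,1]^d$ such that
$$\|D\tau\|\le1,\qquad f^tG\tau\in\SC^r,\qquad
\|D(f^jG\tau)\|\le1\quad(j\le t).$$
\end{lemma}

\begin{proof}
Given $q$, take $\delta$ so small that $|G'|_r\le\delta$ implies
$\|D^r(\delta^{-1}f^qG')\|\le2e^{qL}$. Subdivide the cube so that the pieces of
$G$ satisfy $|G'|_r\le\delta$. Then apply the Yomdin--Gromov lemma every $q$
steps, with a ball of radius $\delta$ containing the corresponding iterate of
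$A$. Each application multiplies the number of pieces by at most
$K(2e^{qL})^{d/r}$, which is less than $e^{\ep q}$ if $q$ is large. A final
subdivision into a bounded number of cubes takes care of the intermediate times
and of the last $q$ steps.
\end{proof}

\section{Appendix III: semicontinuity of the entropy}

\begin{lemma}\label{l.usc}
If ergodic expanding measures $\eta_k$ converge to $\eta$, then
$\limsup h_{\eta_k}(f)\le h_\eta(f)$.
\end{lemma}

\begin{proof}
For $C^\infty$ maps the entropy is upper semicontinuous~\cite{N}. So let $f$ be
a $C^1$ local diffeomorphism, and let $\mathcal B$ be the Borel
$\sigma$-algebra. Choose a finite partition $\SP$ into domains of injectivity,
whose boundary has $\eta$-measure zero.

Each $\eta_k$ has a finite one-sided generator $\mathcal Q$ refining $\SP$;
see~\cite{OV} or~\cite[Appendix III]{AM}. Since
$\SP\vee f^{-1}\mathcal B=\mathcal B$,
$$h_{\eta_k}(f)=H_{\eta_k}(\mathcal Q\,|\,f^{-1}\mathcal B)
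=H_{\eta_k}(\SP\,|\,f^{-1}\mathcal B)\le h_{\eta_k}(f,\SP).$$
The last quantity is upper semicontinuous at $\eta$.
\end{proof}

\end{document}
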